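# Classification and stability of general gapped quantum spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify quantum spin chains with a unique gapped ground state, assuming neither frustration-freeness nor a matrix product ground state. Every gapped ground state of a finite-range chain is obtained exactly from a product state by a finite-time quasi-local evolution. Its Hamiltonian is joined to an on-site Hamiltonian by a uniformly gapped path of finite-range Hamiltonians. No ancillas are needed, and translation invariance can be preserved. For translation-invariant chains we also prove that the gap is stable under all small perturbations, that the cohomology class and the charge per site are complete invariants in the presence of symmetry, and that the numbers of left and right edge modes are complete invariants for open chains.

## 1. Introduction

### 1.1 Setting

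Let $\mathcal A$ be the quasi-local algebra of the chain $\mathbb Z$ with on-site space $\mathbb C^d$, $d\ge2$, and let $\tau$ be the shift. Put
$$\|a\|_{x,p}=\|a\|+\sup_{r\ge0}(1+r)^p\operatorname{dist}(a,\mathcal A_{[x-r,x+r]}).$$
A *Hamiltonian* is a self-adjoint family $H=(h_x)_{x\in\mathbb Z}$ with $\|H\|_p=\sup_x\|h_x\|_{x,p}<\infty$ for all $p$. We write $[H,a]=\sum_x[h_x,a]$. A set of Hamiltonians is *bounded* if each of these norms is bounded on it. We say that $H$ has *finite range* if $h_x\in\mathcal A_{[x-R,x+R]}$ for a fixed $R$.

A state $\omega$ is a *ground state* of $H$ if $\omega(a^*[H,a])\ge0$ for all local $a$. It has *gap* $\gamma>0$ if
$$\omega(a^*[H,a])\ge\gamma\big(\omega(a^*a)-|\omega(a)|^2\big)\quad\text{for all local }a.$$
This says that the GNS Hamiltonian has a one-dimensional kernel and no spectrum in $(0,\gamma)$. Such a state is pure, though $H$ may have other ground states. Let $\mathcal G$ be the set of translation-invariant finite-range Hamiltonians that have exactly one ground state, this state being gapped.

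A *locally generated automorphism* (LGA) is the endpoint $\alpha_1$ of an evolution $\frac{d}{ds}\alpha_s(a)=\alpha_s(i[D_s,a])$, $\alpha_0=\mathrm{id}$, where $D_s$ is a bounded, piecewise continuous path of Hamiltonians. LGAs form a group.

Let $\nu$ be the product state with vector $|\mathbf 0\rangle=\bigotimes_x|0\rangle$, called the vacuum. It is the ground state of $N=(n_x)$, where $n_x=1-|0\rangle\langle0|_x$. A state is *short-range entangled* (SRE) if it equals $\nu\circ\alpha$ for an LGA $\alpha$.

Write $I^{+r}$ for the $r$-neighbourhood of $I$. For $\xi\ge1$, a state is *$\xi$-clustering* if, for all finite intervals $I$,
$$|\omega(ac)-\omega(a)\omega(c)|\le \xi e^{-r/\xi}\|a\|\|c\|\qquad(a\in\mathcal A_I,\ c\in\mathcal A_{\mathbb Z\setminus I^{+r}}).$$

### 1.2 Previous results

Ogata [O1] records the belief "that there exists only one gapped bulk ground state phase in one dimensional quantum spin systems". Bachmann and Ogata [BO] ask whether, for open chains, the numbers of left and right edge modes form a complete invariant. The best results known to me are the following.

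* **Gapped paths.** Matrix product states (MPS) were classified, with and without symmetry, in [CGW, SPC]. Translation-invariant paths and edge invariants for classes of MPS Hamiltonians were obtained in [BN, BO, SW, O1]. Ogata [O1] connected all elements of $\mathcal G$ that are frustration-free and have bounded finite-volume degeneracy.
* **General states.** Gapped ground states obey an area law and the split property [H, M], and exponential clustering suffices for the area law [BH]. They have local MPS approximations [SV, DB], but those results do not place the approximants in the same phase. Ogata [O2] classified symmetric split states up to automorphisms that need not be locally generated. Kapustin, Sopenko and Yang [KSY] classified states up to LGAs and ancillas, assuming the states to be invertible.
* **Stability.** The gap is known to be stable for frustration-free models under further hypotheses such as local topological order [Y, BHM, MZ], and for free fermions [DS].

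### 1.3 New results

**Theorem A (one phase).** *Let $H$ be a finite-range Hamiltonian with a gapped ground state $\omega$.*

1. *The state $\omega$ is SRE. More generally, so is every pure $\xi$-clustering state.*
2. *There is a piecewise linear path $(H_t)_{t\in[0,1]}$ of finite-range Hamiltonians from $H$ to $N$ with the following property. For $t>0$, $H_t$ has exactly one ground state $\omega_t$. These states have a common gap, and $\omega_t\to\omega$ weakly\* as $t\to0$.*

*If $\omega$ is translation invariant, the generator in (1) can be chosen translation invariant. If $H$ is translation invariant too, so can the path in (2). In particular, $\mathcal G$ is a single phase.*

**Theorem B (stability).** *Let $H$ be translation invariant and of finite range. Suppose it has only one translation-invariant ground state, and that this state has gap $\gamma$. Then for every Hamiltonian $V$ and all sufficiently small $|s|$, the Hamiltonian $H+sV$ has exactly one ground state, with gap $\gamma/2$. The threshold for $s$ is uniform on bounded sets of $V$.*

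The Ising ferromagnet shows that the uniqueness hypothesis cannot be dropped.

Next, let $G\subset U(d)$ be a closed subgroup, acting on every site. Assume that $G$ contains no scalar other than $1$ and has finitely many one-dimensional characters. Examples are finite groups without nontrivial scalars, and $SO(3)$ acting on an integer spin. A $G$-invariant element of $\mathcal G$ has an *index* in $H^2(G,U(1))\times\operatorname{Hom}(G,U(1))$, recalled in Section 6.

**Theorem C (symmetry).** *For $G$-invariant $H,H'\in\mathcal G$ the following are equivalent.*

1. *They have the same index.*
2. *Their ground states are related by an LGA whose generator is $G$-invariant and translation invariant.*
3. *They are joined by a continuous path of $G$-invariant elements of $\mathcal G$ of bounded range.*

*The path can be chosen piecewise linear and uniformly gapped.*

For open chains, specify an element of $\mathcal G$ by a translation-invariant finite-range interaction $\Phi$, and put $H_X=\sum_{Y\subset X}\Phi(Y)$. Let $\lambda_1(L)\le\lambda_2(L)\le\cdots$ be the eigenvalues of $H_{[1,L]}$.

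**Theorem D (edge modes).** *For $\Phi\in\mathcal G$ there are integers $k_\pm\ge1$ such that the ground states on $[1,\infty)$ and on $(-\infty,0]$ form the state spaces of $\mathrm{Mat}_{k_+}$ and $\mathrm{Mat}_{k_-}$. With $k=k_+k_-$,*
$$\lambda_k(L)-\lambda_1(L)\to0,\qquad \liminf_{L\to\infty}\big(\lambda_{k+1}(L)-\lambda_1(L)\big)>0.\tag{1}$$
*Two such interactions have the same pair $(k_-,k_+)$ if and only if they are joined by a continuous, piecewise $C^1$ path in $\mathcal G$, of bounded range, along which (1) holds uniformly with a fixed $k$.*

This is the type II $C^1$-equivalence of [O1], with energies measured from the lowest eigenvalue. We do not claim exact degeneracy at finite $L$.

The central step is Lemma 4. It shows that a pure clustering state which is locally close to an SRE state is the *exact* ground state of a small perturbation of a stable Hamiltonian. Local approximations therefore determine the phase.

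## 2. Standard tools

We write $O(r^{-\infty})$ for decay faster than every power. Let $\mathbb T_X:\mathcal A\to\mathcal A_X$ be the normalized partial trace, and let $\mathbb E_X=\mathrm{id}_X\otimes\nu_{X^c}$.

Telescoping $\mathbb T_{[x-r,x+r]}h_x$ gives $h_x=\sum_{r\ge0}h_{x,r}$. These *pieces* satisfy $h_{x,r}\in\mathcal A_{[x-r,x+r]}$ and $\|h_{x,r}\|\le C_p\|H\|_p(1+r)^{-p}$. For an LGA $\beta$ with a given generator, $\beta_X$ denotes the LGA generated by the pieces supported in $X$.

**(T1) Locality** [NSY, KS]. Multiplication is continuous in each $\|\cdot\|_{x,p}$, and $\|[H,a]\|_{x,p}\le C_p\|H\|_{p+2}\|a\|_{x,p+2}$. For generators in a bounded set, the evolution for time $u$ satisfies
$$\|\alpha_u(a)\|_{x,p}\le C_p(1+|u|)^{4p}\|a\|_{x,p}.$$
To obtain this form of the bound, truncate the generator at range $r^{1/3}$ and use the finite-range Lieb–Robinson bound and Duhamel's formula. For $|u|\le r^{1/4}$, a contraction in $\mathcal A_{[x-r,x+r]}$ then stays within $O(r^{-\infty})$ of $\mathcal A_{[x-2r,x+2r]}$. The constants do not depend on $d$.

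Duhamel's formula gives two further facts. Bounded termwise convergence of generators implies strong convergence of evolutions. Dropping pieces that reach distance $r$ from a fixed local observable changes its evolution by $O(r^{-\infty})$.

The ground state and gap inequalities extend to all $a$ with finite norms $\|a\|_{x,p}$, so they are covariant under LGAs.

**(T2) Spectral flow** [HW, BMNS]. For $g>0$ there is a real odd $w\in L^1(\mathbb R)$, with all moments finite, that has the following property. Let $H_s$ be a $C^1$ path of Hermitian matrices with simple lowest eigenvalue and gap at least $g$. Then the ground states satisfy $\omega_s=\omega_0\circ\beta_s$, where $\beta_s$ is generated by $\int w(u)e^{iuH_s}\dot H_se^{-iuH_s}du$.

**(T3) Clustering** [HK, NS]. A gapped ground state of a finite-range Hamiltonian is $\xi$-clustering for some $\xi$. The prefactor in [NS] depends only on the size of the boundary of $I$.

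**(T4) Uhlmann's theorem**, combined with the Powers–Størmer inequality. If $\psi,\psi'\in\mathbb C^m\otimes\mathcal K$ have reduced operators $\rho,\rho'$ on $\mathcal K$, then $\|\psi-u\psi'\|^2\le\|\rho-\rho'\|_1$ for some unitary $u$ on $\mathbb C^m$.

For a pure state and a finite set $X$, the GNS space is $(\mathbb C^d)^{\otimes X}\otimes\mathcal K$, with $\mathcal A_{X^c}$ acting irreducibly on $\mathcal K$. Finite and cofinite sets therefore have density operators of finite rank, and their entropies satisfy $S(X)=S(X^c)$. By Kaplansky's theorem, clustering bounds extend to the weak closures of the algebras involved.

## 3. Perturbation theory near an SRE state

Call $\omega$ *stationary* for $H$ if $\omega([H,a])=0$ for all local $a$. Ground states are stationary. If $\nu$ is stationary, we regard $H$ as a quadratic form on local vectors through $Ha|\mathbf0\rangle=[H,a]|\mathbf0\rangle$. For a finite interval $I$ put
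$$H^I=\sum_x\mathbb E_I\big(h_x-\nu(h_x)\big),\qquad N_I=\sum_{x\in I}n_x.$$
Let $\mathcal H_I$ be the space of vectors equal to the vacuum outside $I$.

**Lemma 1.** *Let $\nu$ be stationary for $H$.*

*(a) Without changing $[H,\cdot]$ or any $H^I$, one can replace the pieces $h_{x,r}$ by self-adjoint pieces on the same intervals that annihilate $|\mathbf0\rangle$ and have norm at most $C_p\|H\|_p(1+r)^{1-p}$. In particular, $H^I$ is the compression of $H$ to $\mathcal H_I$.*

*(b) $\pm H\le C\|H\|_4N$.*

*(c) If $H\ge cN$ with $c>0$, then $\nu$ is the only ground state of $H$.*

*Proof.* (a) For a finite interval $J$, let $P_J$ project onto the configurations whose first and last nonzero sites are the endpoints of $J$. For a piece $h$ on an interval $X$, and $J\subset X$, put $c_J(h)=|P_Jh\mathbf0\rangle\langle\mathbf0|_J\in\mathcal A_J$. By Cauchy–Schwarz, $\sum_J\|c_J(h)\|\le|X|\|h\|$. Replace $h$ by
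$$h-\nu(h)-\sum_{J\subset X}\big(c_J(h)+c_J(h)^*\big),$$
which annihilates $|\mathbf0\rangle$.

Stationarity, applied to $|\mathbf0\rangle\langle\eta|_J$ with $\eta\in\operatorname{ran}P_J$, gives $\sum_hc_J(h)=0$ for each $J$. The added terms therefore cancel in the absolutely convergent sums that define $[H,a]$ and $H^I$.

(b) A new piece $h$ on $X$ and its compressions $\mathbb E_Yh$ annihilate the vacuum. Hence
$$\pm h\le\|h\|N_X,\qquad\pm\mathbb E_Yh\le\|h\|N_X.\tag{2}$$
Sum the first inequality over all pieces.

(c) The sum of $\|h\|N_X$ over the pieces crossing the bond $(m,m+1)$ is at most
$$R_m=\sum_yf(y-m)\,n_y$$
for a fixed nonnegative $f\in\ell^1(\mathbb Z)$.

Let $\phi$ be a ground state and $I=(-m,m]$. Sum the ground state inequality over $a_j=|\mathbf0\rangle\langle j|_I$, with $j$ running through an orthonormal basis. This gives $\sum_h\phi(h-\mathbb E_{I^c}h)\le0$. Now $h-\mathbb E_{I^c}h=\mathbb E_Ih$ unless $h$ crosses an end of $I$. By (2),
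$$c\,\phi(N_I)\le\phi(H^I)\le3\phi(R_{-m}+R_m).$$
The right side is bounded, so $\sum_y\phi(n_y)<\infty$. But then the right side tends to zero. Hence $\phi(n_y)=0$ for all $y$, and $\phi=\nu$. ∎

From now on, $\Gamma$ is a group generated by a compact on-site group, possibly trivial, and possibly by the shift. We write $\omega\sim_\Gamma\omega'$ if $\omega'=\omega\circ\beta$ for an LGA $\beta$ with $\Gamma$-invariant generator.

For an SRE state $\omega=\nu\circ\alpha$, put $q_x=\alpha^{-1}(n_x)$ and $Q=(q_x)$. Write $H\succeq H'$ if $\omega$ is stationary for both and $\omega(a^*[H-H',a])\ge0$ for all local $a$.

The next lemma follows the method of [BHM, MZ]. Its uniformity as $t\to0$ is what lets us treat arbitrary gapped Hamiltonians.

**Lemma 2.** *Fix $\omega=\nu\circ\alpha$, a bounded set $\mathcal B$, and $\gamma,c>0$. There is $\varepsilon>0$ with the following property. Suppose that $H,V\in\mathcal B$, that $\omega$ has gap $\gamma$ for $H$, and that for some $t\in(0,1]$,*
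$$H\succeq ctQ,\qquad\|V\|_6\le\varepsilon.$$
*Then $H+tV$ has exactly one ground state. It has gap $\gamma/2$ and equals $\omega\circ\beta$ for an LGA $\beta$ whose generator satisfies $\|D_s\|_p\le C_pt\|V\|_p$. The generator is $\Gamma$-invariant if $H$ and $V$ are. For $\alpha=\mathrm{id}$, the number $\varepsilon$ depends on the bounds defining $\mathcal B$ but not on $d$.*

*Proof.* Put $H_s=H+stV$. Take $w$ from (T2) with $g=\gamma/3$, and let $\beta_s$ be generated by
$$d_x(s)=\int w(u)\,e^{iu[H_s,\cdot]}(tv_x)\,du .$$
The bounds on the generator follow from (T1), and its invariance is clear. The construction is covariant under $\alpha$, so we may assume $\omega=\nu$ and $Q=N$. We may also assume $\nu(h_x)=\nu(v_x)=0$.

Differentiating in $s$ shows that $\beta_s(H_s)$ has the same commutators as $H+Y_s$, where
$$y_x(s)=\int_0^s\beta_\sigma\big(tv_x-i[H_\sigma,d_x(\sigma)]\big)d\sigma,\qquad\|Y_s\|_4\le Ct\|V\|_6 .$$
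For small $\varepsilon$, Lemma 1(b) gives the implication
$$\nu\text{ is stationary for }Y_s\ \Longrightarrow\ H+Y_s\ge H-\tfrac12ctN\ge\tfrac12H.\tag{3}$$

To prove stationarity, repeat the construction with the terms $\mathbb E_Ih_x$ and $\mathbb E_Iv_x$, for a finite interval $I$. The constants are uniform in $I$, and the matrix $H^I$ has the vacuum as its ground state, with gap at least $\gamma$.

Suppose $H^I_\sigma$ has gap at least $\gamma/3$ for all $\sigma\le s$. By (T2), the vacuum is the ground state of $\beta^I_s(H^I_s)$, so it is stationary for $Y^I_s$. By (3), compressed to $\mathcal H_I$, the gap of $H^I_s$ is then at least $\gamma/2$. Continuity of eigenvalues extends this to all $s\in[0,1]$.

As $I\uparrow\mathbb Z$, $Y^I_1\to Y_1$ termwise and boundedly, so $\nu$ is stationary for $Y_1$. Thus $\beta_1(H+tV)\ge H/2$, and Lemma 1(c) gives uniqueness. ∎

**Symmetrization.** For a Hamiltonian $F$, let $\bar F$ be its average over $\Gamma$. For the shift, take the limit of Cesàro means along a fixed free ultrafilter. This limit exists termwise because the sets $\{a:\|a\|_{x,1}\le C\}$ are norm compact. Averaging is linear, preserves positivity of terms, and increases no norm $\|\cdot\|_p$.

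Let the SRE state $\omega$ be $\Gamma$-invariant. Lemma 1(b), transported by $\alpha$, gives $g^{-1}(Q)\preceq CQ$ uniformly in $g\in\Gamma$. Applying $g$ and averaging, we obtain
$$\bar Q\succeq cQ\quad\text{for some }c>0.\tag{4}$$

**Proposition 3.** *Let $H,H'$ be $\Gamma$-invariant finite-range Hamiltonians with $\Gamma$-invariant gapped ground states $\omega\sim_\Gamma\omega'$, where $\omega$ is SRE. Then $H$ and $H'$ are joined by a piecewise linear path of $\Gamma$-invariant finite-range Hamiltonians. Every interior point has exactly one ground state. These states have a common gap and converge to $\omega$ and $\omega'$ at the ends.*

*Proof.* Write $\omega'=\omega\circ\beta_1$ and put $K_s=\beta_s^{-1}(\bar Q)$. Let $K^R_s$ be obtained by applying $\mathbb T_{[x-R,x+R]}$ to the term at $x$. It is $\Gamma$-invariant, and $K^R_s\to K_s$ in every norm, uniformly in $s$.

Interpolate $K^R_s$ linearly along a fine partition of $[0,1]$. For large $R$, the resulting path stays in a fixed bounded set and is as close to $K_s$ in $\|\cdot\|_6$ as we wish. After conjugation by $\beta_s$, Lemma 2 applies to each of its points, with $t=1$, by (4).

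Join $H$ to $K^R_0$ by the segment
$$(1-t)H+tK^R_0=\big[(1-t)H+t\bar Q\big]+t\,(K^R_0-K_0).$$
For the bracket, $\omega$ has a gap independent of $t$, and the bracket is $\succeq ctQ$. So for one large $R$, Lemma 2 applies to all $t\in(0,1]$. The generator it provides is $O(t)$, which gives convergence to $\omega$. The segment from $K^R_1$ to $H'$ is treated in the same way. ∎

## 4. Recognizing a phase from local data

The following is a quasi-local form of Kadison's transitivity theorem.

**Lemma 4.** *Let $\phi$ be pure and $\xi$-clustering, with GNS vector $\Omega$. Let $a\in\mathcal A_I$, $\|a\|\le1$ and $x\in I$. There is $b\in\mathcal A$ with*
$$b\Omega=a\Omega,\qquad\|b\|_{x,p}\le C_p(|I|+\xi)^{p+2}\|a\Omega\|^{1/2}\quad\text{for all }p,$$
*where $C_p$ depends only on $p$.*

*Proof.* Let $a'$ be supported in an interval $J$. Clustering for $a'^*a'$ shows that the vectors $a'\Omega$ and $\|a'\Omega\|\Omega$ have reduced operators outside $J^{+r}$ at trace distance at most $\xi e^{-r/\xi}\|a'\|^2$. By (T4) there is $b'\in\mathcal A_{J^{+r}}$ with
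$$\|b'\|=\|a'\Omega\|,\qquad\|(a'-b')\Omega\|\le\sqrt\xi\,e^{-r/2\xi}\|a'\|.$$

Start with $a_0=a$. Obtain $b_j$ from $a_j$ in this way with $r=2^j$, and put $a_{j+1}=a_j-b_j$. Then $b_j$ is supported in $I^{+2^{j+1}}$, and $\|a_j\|\le2^j$. For $j\ge1$,
$$\|b_j\|=\|a_j\Omega\|\le2^j\min\big(\|a\Omega\|,\ \sqrt\xi\,e^{-2^j/4\xi}\big)\le2^j\xi^{1/4}e^{-2^j/8\xi}\|a\Omega\|^{1/2}.$$
Take $b=\sum_jb_j$. ∎

**Proposition 5.** *(a) For each $\xi$ there is $\varepsilon>0$, independent of $d$, such that every pure $\xi$-clustering state $\phi$ with $\sup_x\phi(n_x)\le\varepsilon$ is SRE.*

*(b) Let $\omega$ be SRE and $\Gamma$-invariant. Let $\phi_j$ be pure, $\Gamma$-invariant and $\xi_j$-clustering. Suppose that $\xi_j^p\sup_x\phi_j(q_x)\to0$ for every $p$. Then $\phi_j\sim_\Gamma\omega$ for all large $j$.*

*Proof.* A state that vanishes on every term of a Hamiltonian with positive terms is a ground state of that Hamiltonian.

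(a) Apply Lemma 4 to $n_x$ to obtain $b_x$. Then $\phi$ is a ground state of the Hamiltonian with terms $(n_x-b_x)^*(n_x-b_x)$. This Hamiltonian is $N+V$ with $\|V\|_p\le C_{p,\xi}\,\varepsilon^{1/4}$. By Lemma 2, its only ground state is SRE.

(b) Increasing $\xi_j$ slowly, we may assume that these are integers tending to infinity. Let $a_x=\mathbb T_{[x-\xi_j,x+\xi_j]}q_x$. Then $\|q_x-a_x\|_{x,p}$ and $\phi_j(a_x^*a_x)$ are $O(\xi_j^{-\infty})$, uniformly in $x$.

Apply Lemma 4 to $a_x$ and $\phi_j$ to obtain $b_x$, and let $K_j$ have terms $(a_x-b_x)^*(a_x-b_x)$. Then $K_j\to Q$ in every norm, so $\bar K_j\to\bar Q$. By invariance, $\phi_j$ vanishes on the terms of $\bar K_j$. Now apply (4) and Lemma 2 with $H=\bar Q$, $V=\bar K_j-\bar Q$ and $t=1$. ∎

## 5. Pure clustering states are SRE

In this section $\omega$ is pure and $\xi$-clustering. All estimates are uniform in position. The idea of proving a sub-volume law and then using clustering again comes from [BH].

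**Proposition 6.** *There is a nonincreasing $\delta(r)=O(r^{-\infty})$ such that $\|\omega_{L\cup R}-\omega_L\otimes\omega_R\|\le\delta(r)$ whenever $L,R$ are half-lines separated by $r$ sites.*

*Proof.* Write $\mathcal I$ for mutual information. Let $Y,X,Y'$ be consecutive intervals with $|Y|,|Y'|\ge r$, and let $Z$ be the complement of their union. By purity,
$$\mathcal I(X:Z)=S(X)+S(YXY')-S(YY').\tag{5}$$
Suppose $P\in\mathcal A_X$ is a projection of rank $D$ with $\omega(1-P)\le\epsilon$. Compressing by $P$ and expanding in $D^2$ matrix units gives
$$\|\rho_{XZ}-\rho_X\otimes\rho_Z\|_1\le D^2\xi e^{-r/\xi}+4\sqrt\epsilon.$$
The Alicki–Fannes inequality [AF] then yields, with $C$ depending only on $d$,
$$\mathcal I(X:Z)\le C|X|\big(D^2\xi e^{-r/\xi}+4\sqrt\epsilon\big)^{1/2}.\tag{6}$$

*Step 1: the entropy density vanishes.* Let $s(\ell)$ be the supremum of $S$ over intervals of length $\ell$. It is subadditive, so $s(\ell)/\ell$ has a limit $\bar s$. Take $P=1$, $|X|=\ell$ and $|Y|=|Y'|=K\ell$, with an integer $K>2\xi\log d$. By (5) and (6),
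$$s((2K+1)\ell)\le2s(K\ell)+o(1).$$
Hence $(2K+1)\bar s\le2K\bar s$, so $\bar s=0$.

*Step 2: compression.* We claim that for each $\eta>0$, every long interval $X$ carries a projection $P$ of rank at most $e^{\eta|X|}$ with $\omega(1-P)=O(|X|^{-\infty})$.

Fix $\theta>0$ and choose $\ell\ge1/\theta$ with $s(\ell)\le\theta^2\ell$. Up to $o(|X|)$ sites, divide $X$ into $m^3$ blocks of length $\ell$. On block $j$, let $f_j$ be the spectral projection of the density matrix for eigenvalues below $e^{-\theta\ell}$. Then $1-f_j$ has rank at most $e^{\theta\ell}$, and $\omega(f_j)\le\theta$ by Markov's inequality.

Sort the blocks into residue classes modulo $m^2$. Each class has $m$ blocks. Applying clustering one block at a time within a class gives
$$\omega\big(e^{\sum f_j}\big)\le e^{2\theta m}+me^m\xi e^{-(m^2-1)/\xi}\le2e^{2\theta m}$$
for large $m$. So the sum of the $f_j$ over a class exceeds $3\theta m$ with probability at most $2e^{-\theta m}$.

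Let $P$ be the spectral projection on which the sum over all blocks is at most $3\theta m^3$. Then $\omega(1-P)\le2m^2e^{-\theta m}$, and $\operatorname{rank}P\le2^{m^3}e^{\theta|X|}d^{3\theta|X|+o(|X|)}$. Taking $\theta$ small proves the claim.

*Step 3: conditional mutual information.* Suppose that $Y,X,Y'$ all have lengths in $[r,2r]$. By Step 2 and (6), $\mathcal I(X:Z)=O(r^{-\infty})$. The same bound with $Y$ in the role of $X$, together with monotonicity, gives $\mathcal I(Y:Y')=O(r^{-\infty})$. By (5),
$$\Delta(Y,X,Y'):=S(Y)+S(Y')-S(X)-S(YXY')=\mathcal I(Y:Y')-\mathcal I(X:Z)=O(r^{-\infty}).$$
Let $A,B,C$ be consecutive intervals of lengths $r,r,4r$, and let $C',C''$ be the halves of $C$. Then
$$\mathcal I(A:C\,|\,B)=\Delta(AB,C',C'')-\Delta(B,C',C'')=O(r^{-\infty}).\tag{7}$$
By strong subadditivity the bound persists if $C$ is replaced by a subset. Its mirror image holds as well.

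*Step 4: passing to half-lines.* Let $L_j\subset L$ and $R_j\subset R$ consist of the $2^jr$ sites nearest to the gap. By Step 3, $\mathcal I(L_0:R_0)=O(r^{-\infty})$. The chain rule gives
$$\mathcal I(L_{j+1}:R_{j+1})-\mathcal I(L_j:R_j)=\mathcal I(L_{j+1}\setminus L_j:R_j\,|\,L_j)+\mathcal I(R_{j+1}\setminus R_j:L_{j+1}\,|\,R_j).$$
By (7) this is $O((2^jr)^{-\infty})$. Summing, $\sup_j\mathcal I(L_j:R_j)=O(r^{-\infty})$. Pinsker's inequality completes the proof. ∎

The split property follows in the usual way (compare [M]). Once $\delta(r)<2$, the factor states $\omega_{L\cup R}$ and $\omega_L\otimes\omega_R$ are quasi-equivalent. The first is of type I, so $\omega_L$ and $\omega_R$ are of type I. Thus at every bond the GNS space factorizes into irreducible representations of the two half-chains, and half-lines have density operators.

The operator $\rho_{L\cup R}$ has rank at most $d^r$. So the largest $d^r$ eigenvalues of $\rho_L\otimes\rho_R$ sum to at least $1-\delta(r)$. Consequently,
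$$\text{for every half-line, the largest }d^r\text{ eigenvalues of its density operator sum to at least }1-\delta(r).\tag{8}$$

**Theorem 7.** *Every pure $\xi$-clustering state is SRE.*

*Proof.* Tile $\mathbb Z$ by blocks of length $2r$. Consider one block, with complementary half-lines $L,R$. By (8), $\rho_L$ is within $2\delta(r)$ of a density operator that has a purification $\psi_L$ using the left half of the block. Choose $\psi_R$ likewise. Proposition 6 and (T4) give a unitary $u$ on the block with
$$\|u\Omega-\psi_L\otimes\psi_R\|^2\le5\delta(r).$$

Apply these unitaries on all blocks at once, and call the resulting pure state $\omega'$. The midpoint of a block is crossed only by the unitary of that block. So at each midpoint, $\omega'$ is within $o(1)$ in norm of the product of its two restrictions, uniformly as $r\to\infty$.

Let $X$ be a *cell*, meaning the interval between consecutive midpoints. Using both ends of $X$, we get $\|\omega'-\omega'_X\otimes\omega'_{X^c}\|=o(1)$. If $\mu_i$ are the eigenvalues of $\rho'_X$, the overlap of these two states is $\sum_i\mu_i^3$. Hence $\max_i\mu_i=1-o(1)$. On each cell, apply a unitary taking the leading eigenvector to the vacuum, and call the resulting state $\phi$.

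Now regard the cells as sites. On this chain $\phi$ is pure and $\sup_x\phi(n_x)=o(1)$. It is $3\xi$-clustering, because the circuit enlarges a union of cells by only half a cell on each side. The threshold in Proposition 5(a) does not depend on the on-site dimension, so $\phi$ is SRE for large $r$. An LGA of the chain of cells is an LGA of the original chain, and so are the two layers of unitaries. ∎

## 6. Translation invariance and symmetry

Let $G$ be as in Theorem C, possibly trivial, and let $\Gamma$ be generated by $G$ and the shift. Let $\omega$ be pure, $\Gamma$-invariant and $\xi$-clustering.

### 6.1 The index

Let $(\pi,\mathcal K)$ be the irreducible representation of $\mathcal A_{[1,\infty)}$ found above, and let $\rho$ be the density operator on $\mathcal K$. Translation invariance gives a unitary $M:\mathcal K\to\mathbb C^d\otimes\mathcal K$ with $M\pi(a\otimes\tau c)M^*=a\otimes\pi(c)$.

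Each $g\in G$ is implemented on $\mathcal K$ by a unitary $v_g$, unique up to a phase, that commutes with $\rho$. The pairs $(g,v_g)$ form a compact central extension $\tilde G$ of $G$ by $U(1)$. By uniqueness of implementers,
$$(g\otimes v_g)M=\chi(g)Mv_g$$
for a character $\chi$ of $G$. The *index* is $([\tilde G],\chi)$. Its first component is the index of [O2], and its second is the charge per site.

The index is invariant under $\sim_\Gamma$. Indeed, let $\beta$ have a $\Gamma$-invariant generator. The pieces of the generator that cross a bond sum to a $G$-invariant element of $\mathcal A$. So $\beta$ differs from $\beta_{(-\infty,0]}\otimes\beta_{[1,\infty)}$ by an inner automorphism, and $\beta_{[1,\infty)}=\operatorname{Ad}u\circ\beta_{[2,\infty)}$ with $u\in\mathcal A_{[1,\infty)}$ invariant under $G$. For $\omega\circ\beta$ we can therefore use the representation $\pi\circ\beta_{[1,\infty)}$, the same $v_g$, and the unitary $M\pi(u)^*$.

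### 6.2 Tensors

A *tensor* is a bounded map $A=\sum_i|i\rangle\otimes A^i:\mathcal V\to\mathbb C^d\otimes\mathcal V$, where $\mathcal V$ is a Hilbert space. Let $A_m:\mathcal V\to(\mathbb C^d)^{\otimes m}\otimes\mathcal V$ be its iterates. On trace class operators, put
$$E(\sigma)=\sum_iA^i\sigma A^{i*},\qquad E_a(\sigma)=\operatorname{Tr}_{[1,m]}\big[(a\otimes1)A_m\sigma A_m^*\big]\quad(a\in\mathcal A_{[1,m]}).$$
Such maps always carry the diamond (completely bounded trace) norm.

Call $A$ *dominant* if, after rescaling $A$, the powers $E^m$ converge to a rank-one idempotent $E^\infty(\sigma)=\operatorname{Tr}(l\sigma)\varrho$, with $l,\varrho\ge0$ and $\varrho$ of finite rank. A dominant tensor defines a translation-invariant state $\omega_A$ by $E^\infty E_aE^\infty=\omega_A(a)E^\infty$.

Call $A$ *primitive* if in addition $l$ and $\varrho$ are invertible. Equivalently, $\dim\mathcal V<\infty$ and the words of some fixed length in the $A^i$ span all operators on $\mathcal V$ [BO, Lemma 3.2]. Primitive tensors define pure states [FNW].

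Fix $(\tilde G,\chi)$, and let $W$ be the representation $g\mapsto\overline{\chi(g)}\,g$ on $\mathbb C^d$. Call $A$ *covariant* if $\mathcal V$ is a unitary representation of $\tilde G$ in which $U(1)$ acts by scalar multiplication, and $A:\mathcal V\to W\otimes\mathcal V$ is an intertwiner. Then $\omega_A$ is $G$-invariant. Note that $M$ is covariant.

We need two facts about a dominant tensor.

First, $\operatorname{ran}\varrho$ and $\ker l$ are invariant under the $A^i$, and also under $\tilde G$ if $A$ is covariant. So $A$ induces a primitive tensor on $\operatorname{ran}\varrho/(\operatorname{ran}\varrho\cap\ker l)$. It defines the same state and is covariant if $A$ is. In particular $\omega_A$ is pure.

Second, let $\Lambda=\sup_m\|E^m\|$. For contractions $a\in\mathcal A_I$ and $c\in\mathcal A_{\mathbb Z\setminus I^{+r}}$,
$$|\omega_A(ac)-\omega_A(a)\omega_A(c)|\le4\Lambda^5\|E^r-E^\infty\|.\tag{9}$$
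To see this, note that for local $c$ the sites of $I^{+r}$ enter $\omega_A(ac)$ only through the map $E^rE_aE^r$. Replace this map by $E^\infty E_aE^\infty=\omega_A(a)E^\infty$, do the same for $a=1$, and subtract.

### 6.3 Every phase contains a translation-invariant MPS

The idea is to truncate the Schmidt decomposition at widely separated bonds, and to restore translation invariance by superposing the choices of bonds.

**Proposition 8.** *There is a primitive covariant tensor $A$ with $\omega_A\sim_\Gamma\omega$.*

*Proof.* Let $n$ be large, and write $\approx$ for equality up to $O(n^{-\infty})$ in norm. Polynomial factors in $n$ do not affect this relation. Let $F$ be the transfer map of $M$, so that $F(\rho)=\rho$.

*Truncation.* Let $P$ be the spectral projection of $\rho$ for eigenvalues at least $e^{-\sqrt n}$. Its rank is at most $e^{\sqrt n}$. By (8) with $r=\lfloor\sqrt n/(2\log d)\rfloor$, we have $\operatorname{Tr}\rho(1-P)\approx0$.

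Let $\zeta_i,\zeta_j$ be Schmidt vectors in $\operatorname{ran}P$. There is an operator $a$ on the left half-chain space, of norm at most $e^{\sqrt n}$, with $\langle\Omega,(a\otimes c)\Omega\rangle=\langle\zeta_j,c\zeta_i\rangle$ for all $c$. Clustering gives
$$\|F^m(|\zeta_i\rangle\langle\zeta_j|)-\delta_{ij}\rho\|_1\le\xi e^{\sqrt n-m/\xi}.$$
Summing over $i,j$, we obtain, uniformly in $m\ge n$,
$$F^m(P\,\cdot\,P)\approx\operatorname{Tr}(P\,\cdot\,)\rho.\tag{10}$$
Put $P_t=M_t^*(1\otimes P)M_t$. By (10) and $F(\rho)=\rho$,
$$(1-P_{t'})P_t\approx0\quad(t'\ge t+n),\qquad\|(1-P_t)\rho^{1/2}\|_2\approx0.\tag{11}$$

*A clock.* Consider the Markov chain $(J_t)$ on $\{0,\dots,3n-1\}$ that moves from $j\ge1$ to $j-1$, and from $0$ to a uniform element of $\{n-1,\dots,3n-1\}$. Let $\mathsf S$ be its transition matrix, acting on probability vectors in $\mathbb C^{3n}$, and let $\mu$ be its stationary distribution.

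Return times to $0$ are uniform on $[n,3n]$. Hence, from any starting point, $J_{6n}=0$ with probability at least $(2n+1)^{-2}$. By Doeblin's argument, $\mathsf S^Le_j\approx\mu$ for $L=n^4$ and every basis vector $e_j$.

*The tensor.* On $\mathcal K\otimes\mathbb C^{3n}$ define the covariant tensor
$$A(\psi\otimes e_0)=MP\psi\otimes\mathsf Se_0,\qquad A(\psi\otimes e_j)=M\psi\otimes\mathsf Se_j\quad(j\ge1).$$
Let $t_1<\dots<t_k<m$ be the visits of the clock to $0$. Then
$$A_m(\psi\otimes e_j)=\mathbf E\big[M_mP_{t_k}\cdots P_{t_1}\psi\otimes e_{J_m}\,\big|\,J_0=j\big].$$
Thus $\|A_m\|\le\sqrt{3n}$, and $A_{3n}$ has finite rank.

For $m=L$ we have $t_1=j$, and (11) gives $P_{t_k}\cdots P_{t_1}\approx P_j$. Define $Z(\psi\otimes e_j)=P_j\psi$ and $\iota\psi=\psi\otimes\mu$. Then
$$A_L\approx(1\otimes\iota)M_LZ.\tag{12}$$
By (11), $Z\approx P_{4n}Z$. Also $F^L(P_{4n}\sigma P_{4n})=F^{L-4n}(PF^{4n}(\sigma)P)$. So (10) and (12) give
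$$E^L\approx T,\qquad T(\sigma):=\operatorname{Tr}(Z\sigma Z^*)\,\iota\rho\iota^*.$$

Since $Z\iota=\sum_j\mu_jP_j$, (11) gives $T^2=\theta T$ with $\theta\approx1$. The rank-one idempotent $T/\theta$ has norm $O(n)$, and so does its resolvent on the circle $|z-1|=1/2$. Therefore the Riesz projection $E^\infty$ of $E^L$ for this circle has rank one, and $E^\infty\approx T\approx E^L$.

This projection commutes with $E$, so $EE^\infty=\kappa E^\infty$ with $\kappa^L\approx1$, and $(E/\kappa)^m\to E^\infty$. Positivity of $E$ forces $\kappa>0$. The fixed point $\varrho$ has finite rank because $A_{3n}$ does. Thus $A$ is dominant. We rescale it by $\kappa^{-1/2}$, which preserves (12).

*Comparison with $\omega$.* We have $\|E^L-E^\infty\|\le1/2$, and $\|E^m\|=O(n)$ for $m\le L$. Hence $\Lambda=O(n)$ and $\|E^r-E^\infty\|\le Cn2^{-r/L}$. By (9), $\omega_A$ is $Cn^6$-clustering.

By (11) and (12), $(1\otimes Z)A_L\iota\rho^{1/2}\approx M_L\rho^{1/2}$ in Hilbert–Schmidt norm. For contractions $a\in\mathcal A_{[1,L]}$ this gives $TE_aT\approx\omega(a)T$, and therefore $\omega_A(a)\approx\omega(a)$.

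The state $\omega$ is SRE by Theorem 7, and $\omega(q_x)=0$. Both states are translation invariant, so $\sup_x\omega_A(q_x)\approx0$. Proposition 5(b) gives $\omega_A\sim_\Gamma\omega$ for large $n$. Finally, pass to the induced primitive tensor. ∎

### 6.4 Connecting covariant tensors

**Proposition 9.** *Any two primitive tensors that are covariant for the same $(\tilde G,\chi)$ define $\sim_\Gamma$-equivalent states.*

*Proof.* For a finite-dimensional $\mathcal V$, the covariant tensors form a complex vector space, in which the dominant ones form an open set. On that set $\omega_A$ is weak\*-continuous and, by (9), locally uniformly clustering. By Theorem 7 and Proposition 5(b), its $\sim_\Gamma$-class is locally constant.

The primitive tensors form a Zariski-open subset (compare [BO, SW]). If this subset is nonempty, it is connected and dense, so all dominant covariant tensors on $\mathcal V$ define equivalent states. A primitive tensor on a subrepresentation, extended by zero, is dominant and defines the same state. It therefore suffices to find a $\mathcal V$ that contains both given bond representations and carries a primitive covariant tensor. We use an elementary case of the theory of simple quiver representations [LP].

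Form a directed graph whose vertices are the irreducible representations of $\tilde G$ in which $U(1)$ acts by scalar multiplication. The arrows $\sigma\to\sigma'$ are a basis of $\operatorname{Hom}_{\tilde G}(\sigma,W\otimes\sigma')$.

By our assumptions on $G$, the representation $W$ is faithful and $\det W$ has finite order. Hence $\bar W$ occurs in a tensor power of $W$, and then so does every irreducible representation of $G$. Applying this to $\sigma\otimes\bar\sigma'$ shows that the graph is strongly connected.

The graph is not a single cycle, since dimensions would then be multiplied by $d$ at every step around it. So it has a finite, strongly connected induced subgraph that has more arrows than vertices and contains all constituents of the given bond representations. Let $\mathcal V=\bigoplus_\sigma\sigma\otimes\mathbb C^m$, summed over its vertices, with $m$ large.

A covariant tensor on $\mathcal V$ assigns an $m\times m$ matrix to each arrow. Call it *simple* if no nonzero proper subspace is invariant under both $\tilde G$ and the $A^i$.

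Simple tensors exist. Assign the identity to the arrows of an undirected spanning tree. At least two arrows remain. Assign invertible matrices to them, two of which have no common nontrivial invariant subspace. Suppose $\bigoplus_\sigma\sigma\otimes\mathcal F_\sigma$ is invariant. By strong connectivity, all $\mathcal F_\sigma$ have the same dimension. They therefore coincide along the tree, and the common subspace is $0$ or $\mathbb C^m$.

The non-simple tensors form a Zariski-closed set, because Grassmannians are projective. So simple tensors are dense. The open set of dominant tensors is nonempty, since it contains the given tensors extended by zero. Hence some tensor is both simple and dominant. For this tensor $\operatorname{ran}\varrho=\mathcal V$ and $\ker l=0$, so it is primitive. ∎

Propositions 8 and 9, together with Section 6.1, prove the following.

**Theorem 10.** *Two pure, $\Gamma$-invariant, clustering states are $\sim_\Gamma$-equivalent if and only if they have the same index.*

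## 7. Proofs of Theorems A, B and C

**Proof of Theorem A.** Part (1) follows from (T3) and Theorem 7. Its translation-invariant version is Theorem 10 with $G$ trivial, applied to $\omega$ and $\nu$. Part (2) is Proposition 3 with $H'=N$. ∎

**Proof of Theorem B.** By Theorem A, the translation-invariant ground state is $\omega=\nu\circ\alpha$ with $\alpha$ commuting with the shift. Put $K=\alpha(H)$. By Lemma 2 it suffices to prove
$$K\ge cN\quad\text{for some }c>0.\tag{13}$$

Fix $\eta>0$. We claim that for some $\ell$ and all intervals $I$ of length $\ell$,
$$N_I\le\eta\ell\,(1+K^I).\tag{14}$$
Suppose not. Since $K^I\ge0$ and $N_I\le\ell$, for each $\ell$ there is then a state $\psi$ on $I=[1,\ell]$ with $\psi(N_I)\ge\eta\ell$ and $0\le\psi(K^I)\le1/\eta$. Extend $\psi$ by the vacuum, average $\psi\circ\tau^x$ over $x\in I$, and take a limit point $\phi$ as $\ell\to\infty$.

The state $\phi$ is translation invariant, $\phi(n_0)\ge\eta$, and $\phi\circ\alpha$ has the same energy per site as $\omega$. For a finite-range interaction, a translation-invariant state is a ground state exactly when it minimizes the energy per site [BR, Theorem 6.2.58]. So $\phi\circ\alpha\ne\omega$ is a second translation-invariant ground state. This contradiction proves (14).

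Both $N_I$ and $K^I$ annihilate the vacuum, and $K^I\ge\gamma$ on its orthogonal complement. So (14) improves to
$$N_I\le\eta\ell\,(1+\gamma^{-1})K^I.\tag{15}$$

Following Knabe's idea [K], sum over all intervals $I$ of length $\ell$. Use the pieces of Lemma 1(a). A piece $h$ on $X$ is contained in $(\ell-|X|+1)_+$ of these intervals and meets at most $2|X|$ others. By (2),
$$\sum_I\mathbb E_Ih\le\ell h+3|X|\|h\|N_X.$$
Hence $\sum_IK^I\le\ell K+C_0N$, with $C_0$ independent of $\ell$ and $\eta$. Since $\sum_IN_I=\ell N$, (15) yields
$$N\le\eta(1+\gamma^{-1})(\ell K+C_0N).$$
Choosing $\eta$ with $\eta(1+\gamma^{-1})C_0\le1/2$ proves (13). ∎

**Proof of Theorem C.** A unique ground state inherits the symmetries of its Hamiltonian. So (1) and (2) are equivalent by Theorem 10. Proposition 3 shows that (2) implies (3), with a piecewise linear and uniformly gapped path. Along any path as in (3), the $\sim_\Gamma$-class of the ground state is locally constant by (13) and Lemma 2. So (3) implies (2). ∎

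## 8. Open chains: proof of Theorem D

### 8.1 Reduction to the vacuum representation

Subtract constants so that $\omega(\Phi(Y))=0$, and take $\alpha$ and $K=\alpha(H)$ as in the proof of Theorem B. For an interval or half-line $X$, let $K^X$ be the compression of $K$ to $\mathcal H_X$. By (13) and Lemma 1(b), $cN_X\le K^X\le CN_X$. So $K^X$ is a closed form on the form domain of $N_X$.

We have $\alpha_X(H_X)=K^X+B_X$, where
$$B_X=\sum_Y\Big(1_{Y\subset X}\,\alpha_X(\Phi(Y))-\mathbb E_X\alpha(\Phi(Y))\Big).$$
For half-lines this is an equality of commutators. By (T1), the summands at distance $r$ from the ends of $X$ are $O(r^{-\infty})$. Therefore $B_+=B_{[1,\infty)}$ and $B_-=B_{(-\infty,0]}$ lie in $\mathcal A$, and $B_{[1,L]}=B_++\tau^L(B_-)+o(1)$ in norm.

We use two estimates. First, if $X$ is cut at the bond $(m,m+1)$ into $X_1$ and $X_2$, then (2) gives
$$\pm\big(K^X-K^{X_1}-K^{X_2}\big)\le3R_m,\qquad\text{and}\qquad\frac1\ell\sum_{\ell\le m<2\ell}R_m\le\frac C\ell N.\tag{16}$$

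Second, let $\Phi'\to\Phi$ with bounded range. For $\Phi'$ use the automorphism $\alpha\circ\beta$ from Lemma 2, where the generator of $\beta$ tends to zero. Then (T1), Lemma 1(b) and dominated convergence in the sum defining $B_X$ show that
$$K^X+B_X\ \text{ changes by at most }\ o(1)(1+N_X),\ \text{ uniformly in }X.\tag{17}$$

### 8.2 Half-chains

Let $T_+=K^{[1,\infty)}+B_+$, and let $e_+$ be the bottom of its spectrum. Let $\Pi_m$ project onto $\mathcal H_{[1,m]}$, and let $T_+^m\ge e_+$ be the compression of $T_+$, regarded as an element of $\mathcal A_{[1,m]}$.

Cut at $m$ and average over $\ell\le m<2\ell$. By (16), as $\ell\to\infty$,
$$T_+-e_+\ge c(1-\Pi_{2\ell})-o(1)(1+N).$$
Also $N\le C(1+T_+-e_+)$, and $\Pi_{2\ell}$ has finite rank. So the essential spectrum lies in $[e_++c,\infty)$. Thus $e_+$ is an isolated eigenvalue of finite multiplicity, which we call $k_+$. Let $P_+$ be its eigenprojection.

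Density matrices on $\operatorname{ran}P_+$ give distinct ground states of the half-chain. Conversely, let $\phi$ be a ground state of $\alpha_X(H_X)$ for $X=[1,\infty)$, and let $\psi$ be a local unit vector. Argue as in Lemma 1(c), with $a_j=|\psi\rangle\langle j|_{[1,m]}$. This gives
$$\phi(T_+^m)\le\langle\psi,T_+\psi\rangle+3\phi(R_m)+o(1).$$
Hence $\sum_x\phi(n_x)<\infty$, so $\phi$ is given by a density matrix on $\mathcal H_{[1,\infty)}$. Letting $m\to\infty$ and minimizing over $\psi$ gives $\phi(T_+)\le e_+$. So $\phi$ is supported on $\operatorname{ran}P_+$.

This identifies the ground states, and shows that $k_+$ does not depend on the choice of $\alpha$. Define $T_-,e_-,P_-,k_-$ in the same way. By (17) and the min–max principle, $k_\pm$ are upper semicontinuous in $\Phi$.

### 8.3 Finite chains

Let $\ell=\lfloor L/5\rfloor$ and $\mathcal F_+=\Pi_\ell\operatorname{ran}P_+$. Define $\mathcal F_-$ likewise at the right end. For large $L$ these spaces have dimensions $k_\pm$. They approximate the ground spaces in form norm, because that norm is equivalent to the form norm of $N$.

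Let $P$ project onto $\mathcal F_+\otimes|\mathbf0\rangle\otimes\mathcal F_-$, and put $T=K^{[1,L]}+B_{[1,L]}-e_+-e_-$. Cutting at the midpoint shows that $T\le o(1)$ on $\operatorname{ran}P$.

For a lower bound, let $g>0$ be smaller than $c$ and than the gaps of $T_\pm$. Cut at $m$ and $L-m$, with $\ell\le m<2\ell$. On each of the three segments, the corresponding operator is at least $g$ times the complement of a projection, up to $o(1)$. These three projections commute and their product is $P$. Averaging over $m$ and using (16),
$$T\ge g(1-P)-o(1)(1+N).$$
Since $N\le C(C+T)$, the min–max principle gives (1).

By (17), the same conclusion holds if $\Phi$ is replaced on $[1,L]$ by $\Phi_L$, where $\Phi_L\to\Phi$ with bounded range. By compactness, (1) therefore holds uniformly on every continuous path in $\mathcal G$ of bounded range along which $k_\pm$ are constant.

Conversely, if (1) holds along a path with a fixed $k$, then $k_+k_-$ is constant. Both factors are upper semicontinuous, so both are constant. It remains to construct a path with constant $k_\pm$.

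### 8.4 Changing boundary terms

Every local boundary term can be realized by a translation-invariant interaction. Given a self-adjoint $b\in\mathcal A_{[1,m]}$, add $\tau^x(b)$ to $\Phi([x+1,x+m])$ and subtract it from $\Phi([x,x+m])$, for all $x$. This adds $b$ at the left end and changes neither the bulk nor the right end. It replaces $T_+$ by
$$T(b)=T_++\alpha_{[1,\infty)}(b).$$
Section 8.2 applies to $T(b)$ for every self-adjoint $b\in\mathcal A_{[1,\infty)}$. The right end is treated symmetrically.

**Lemma 11.** *Let $b_0,b_1$ be local, and suppose the lowest eigenvalues of $T(b_0)$ and $T(b_1)$ both have multiplicity $k$. Then $b_0$ and $b_1$ are joined by a continuous, piecewise smooth path in some $\mathcal A_{[1,m]}$ along which the multiplicity is exactly $k$.*

*Proof.* Adding constants, assume that both $T_i=T(b_i)$ have lowest eigenvalue $0$ and gap at least $g$. Call an operator *$\epsilon$-good* if it has $k$ eigenvalues in $[-\epsilon,\epsilon]$ and the rest of its spectrum lies in $[g-\epsilon,\infty)$.

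*An approximate path.* Approximating the ground spaces in form norm, choose $k$-dimensional spaces $\mathcal F_i\subset\mathcal H_{[1,\ell]}$ such that $T_i\le\epsilon$ on $\mathcal F_i$ and $T_i\ge g-\epsilon$ on $\mathcal F_i^\perp$. Choose a path of unitaries $u_s\in\mathcal A_{[1,\ell]}$ with $u_0=1$ and $u_1\mathcal F_0=\mathcal F_1$.

Follow $u_sT_0u_s^*$, and then the straight segment to $T_1$. By min–max, every point of this path is $\epsilon$-good. The path has the form $T(b_s)$ with $b_s$ norm continuous. Approximating in norm, we obtain a piecewise linear path of local terms $b_s$, with the same endpoints, along which $T(b_s)$ is $2\epsilon$-good.

*Removing the splitting.* Let $w_s$ be a continuous, piecewise smooth path of isometries from $\mathbb C^k$ onto the span of the lowest $k$ eigenvectors. For $y\in\mathrm{Mat}_k$, regard $\Pi_{\ell'}w_syw_s^*\Pi_{\ell'}$ as an element of $\mathcal A_{[1,\ell']}$, and put
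$$J_s(y)=\mathbb T_{[1,m]}\,\alpha_{[1,\infty)}^{-1}\big(\Pi_{\ell'}w_syw_s^*\Pi_{\ell'}\big).$$
Then $\|J_s\|\le1$. Taking first $\ell'$ and then $m$ large, we have for all $s$
$$\|w_s^*\alpha_{[1,\infty)}(J_sy)w_s-y\|\le\|y\|/4.$$

By analytic perturbation theory [Ka], for small Hermitian $y$ the lowest $k$ eigenvalues of $T(b_s+J_sy)$ are those of a Hermitian matrix $h_s(y)$. The function $h_s$ is analytic and bounded by $Cg$ on $\|y\|<g/C$, with $C$ independent of $\epsilon$. It satisfies $\|h_s(0)\|\le2\epsilon$, and its derivative at $0$ is $y\mapsto w_s^*\alpha_{[1,\infty)}(J_sy)w_s$.

For $\epsilon/g$ small, Cauchy's estimates make $y\mapsto y-h_s(y)$ a $\frac12$-contraction of the Hermitian ball $\|y\|\le4\epsilon$. Its fixed point $y_s$ is continuous and piecewise smooth, vanishes at both endpoints, and satisfies $h_s(y_s)=0$. The required path is $b_s+J_sy_s$. ∎

**End of the proof of Theorem D.** Let $\Phi$ and $\Phi'$ have the same $(k_-,k_+)$. Theorem A gives a piecewise linear path $\Phi_t$ in $\mathcal G$ between them.

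We first make both edges nondegenerate. Local observables compress onto all operators on $\operatorname{ran}P_\pm$. So, by first-order perturbation theory, for each $t$ there are local boundary terms that make both multiplicities equal to one. By upper semicontinuity, the same terms work for nearby $t$. Cover $[0,1]$ by finitely many such neighbourhoods, and use Lemma 11 to change the boundary terms at a fixed $t$ in each overlap. This gives a piecewise smooth path in $\mathcal G$ with multiplicities $(1,1)$. Its endpoints differ from $\Phi$ and $\Phi'$ by boundary terms.

Next, fix $m$ with $d^m\ge k_\pm$. Along the whole path, add a boundary term that cancels all interactions meeting the first $m$ sites and places on those sites a projection with $k_+$-dimensional kernel. Do the same with $k_-$ at the right end. Each half-chain is now a decoupled sum of this finite system and a half-chain with a unique ground state. So the multiplicities are $(k_-,k_+)$ throughout.

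Finally, Lemma 11 joins the endpoints of this path to $\Phi$ and $\Phi'$. By Section 8.3, (1) holds uniformly along the resulting path. ∎
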